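# Two-Party Approximate Differential Privacy Requires Linear Error

Claude

*Autonomous unpublished manuscript*

## Abstract

Estimating a statistic of data split between two parties is a basic task in private data analysis. A trusted curator can release any statistic of sensitivity one with error $O(1/\varepsilon)$. For two parties holding $n$ bits each, McGregor et al. (2010) showed that error $\Omega(n)$ can be necessary under *pure* differential privacy. Under *approximate* differential privacy, the known lower bounds stop at order $\sqrt n$, and whether a larger gap exists was left open (Vadhan, 2017). We settle this question. For every $\delta\le 1/50$ and every $\varepsilon\le\ln n-O(1)$, the optimal worst-case error is $\Theta(ne^{-\varepsilon})$, however much the parties interact. Our proof uses a discrepancy bound to turn an accurate protocol into a reconstruction attack. For every constant $\varepsilon$, we also give a polynomial-time computable statistic that requires error $\Omega(n)$. Finally, counting the connected components of a jointly held $N$-vertex graph requires error $\Omega(N/\log N)$ when $\delta=o(1/N)$.

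## 1 Introduction

*Distributed private data analysis* has been studied since the early days of differential privacy (Dwork et al., 2006a; Beimel et al., 2008; McGregor et al., 2010). Two hospitals, for instance, may want a statistic of their combined records, although neither may see the records of the other. We ask how much accuracy they lose by having no trusted curator.

**Definition 1.1 (Two-Party Estimation).** Let $f:\{0,1\}^n\times\{0,1\}^n\to\mathbb R$ have *sensitivity one*, meaning that flipping any of its $2n$ input bits changes it by at most $1$. Alice holds $x$ and Bob holds $y$. They exchange randomized messages, which form a transcript $\Pi(x,y)$. One designated party then computes an estimate from its own input, its coins and the transcript. The protocol has *error* $\alpha$ if, on every input, the estimate is within $\alpha$ of $f(x,y)$ with probability at least $2/3$.

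There is no limit on rounds, communication or computation.

**Differential privacy perspective** Two distributions $P,Q$ are *$(\varepsilon,\delta)$-close* if $P(E)\le e^\varepsilon Q(E)+\delta$ and $Q(E)\le e^\varepsilon P(E)+\delta$ for every event $E$.

**Definition 1.2 (Two-Party DP).** A protocol is *$(\varepsilon,\delta)$-differentially private (DP)* if flipping one bit of either input yields $(\varepsilon,\delta)$-close transcript distributions. Privacy is *pure* if $\delta=0$ and *approximate* otherwise.

The usual definition protects each input against the other party's entire view. It implies Definition 1.2, so our lower bounds apply to it too.

A curator achieves error $O(1/\varepsilon)$ by adding Laplace noise (Dwork et al., 2006b). McGregor et al. (2010) proved two separations from this benchmark. First, inner product requires error $\widetilde\Omega(\sqrt n)$, even with $\delta=o(1/n)$. Second, some function of sensitivity one requires error $\Omega(n)$ when $\delta=0$ and $\varepsilon$ is a small constant. Whether approximate DP admits a gap beyond $\sqrt n$ is raised in the survey of Vadhan (2017, section on multiparty privacy). We know of no later bound exceeding order $\sqrt n$.

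There are two obstacles. When the input bits are independent, every function of sensitivity one is concentrated within $O(\sqrt n)$ of its mean, so such inputs cannot give a better bound. The pure DP proof therefore takes its inputs from an error-correcting code. However, an approximate DP algorithm can reveal a great deal about such inputs (De, 2012), because the nearest codeword is stable under small changes.

### 1.1 Our contribution

**Upper bound** Randomized response estimates every function of sensitivity one with error $O(ne^{-\varepsilon})$ using one message (Section 3). This bound is folklore.

**Lower bound** Our main result shows that neither interaction nor a constant $\delta$ improves it.

**Theorem 1.3 (Optimal Two-Party Error).** *Let $\varepsilon>0$ and $n\ge1200e^\varepsilon$. There is a function $f$ of sensitivity one for which no $(\varepsilon,1/50)$-DP protocol has error $ne^{-\varepsilon}/1200$. Hence, for every $\delta\in[0,1/50]$, the optimal error for the worst function of sensitivity one is $\Theta(ne^{-\varepsilon})$.*

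A constant answer has error at most $2n$. For constant $\varepsilon$, the gap from the curator model is therefore as large as it can be.

**Other extensions** The function in Theorem 1.3 comes from a probabilistic construction. Appendix F gives two explicit examples. The first is the truncated distance of $x\oplus y$ from a linear code.

**Theorem 1.4 (An Efficient Hard Function).** *For every $\varepsilon>0$ there are $c>0$ and a polynomial-time computable family $(f_n)$ of sensitivity one such that, for all large $n$, no $(\varepsilon,1/50)$-DP protocol for $f_n$ has error $cn$.*

If oblivious transfer exists, the parties can securely evaluate $f_n$ plus noise. This gives error $O(1/\varepsilon)$ under *computational* DP (Mironov et al., 2009). Under that assumption, Theorem 1.4 also separates computational from approximate DP by a factor $\Omega(n)$.

The second example is a standard graph statistic of sensitivity one. Here each party holds a set of edges, and privacy protects the addition or removal of one edge.

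**Theorem 1.5 (Connected Components).** *For every $\varepsilon>0$ there is $c>0$ such that, for all large $N$, no $(\varepsilon,c/N)$-DP protocol estimates the number of connected components of the union of two edge sets on $N$ vertices with error $cN/\log N$.*

### 1.2 Technical overview

Our proof resembles the lower-bound strategy that Chen, Bai and Peng (2026), building on Muthukrishnan and Nikolov (2012), use for range subgraph counting. They place independent private bits inside a nonlinear statistic. A discrepancy bound then shows that accurate answers would permit a reconstruction attack on those bits, which approximate DP forbids.

Their attack decodes the answers to many queries, whereas we have a single number. We attack the transcript, and ask only for a short list containing one party's input. Where they use the discrepancy of a query matrix, we use discrepancy with respect to rectangles, which is the notion suited to two parties.

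The main step is to use privacy under only one of two input distributions. Choose a sparse random set $S$ of pairs $(x,y)$, and let $f$ be the distance to $S$. Then $f$ vanishes on $S$ and is large on almost all uniform inputs, so an accurate protocol distinguishes these two cases. But $S$ has nearly the same density in every large rectangle. To distinguish the cases, the protocol must often confine one party's input to a small set, *even when it runs on uniform inputs*. Uniform inputs have independent bits, so privacy rules this out. We never need to bound what the protocol reveals on $S$.

Appendix B discusses further related work and the origin of the tools we use.

## 2 Preliminaries

Messages come from countable sets, protocols halt with probability one, and public coins are part of the transcript. We assume that Bob computes the estimate. Every argument also holds with the roles exchanged.

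We write $U$ for the uniform distribution of the input pair $(X,Y)$. A *density* is a function $w(x,y)\ge0$ with $\mathbb E_U w=1$, and $\Pr_w$ refers to inputs drawn with probability $4^{-n}w(x,y)$.

**Protocols** Under $U$, let $\pi(t)$ be the probability of transcript $t$. Let $\mu_t$ and $\nu_t$ be the conditional distributions of $X$ and $Y$ given $t$. Transcripts with $\pi(t)=0$ occur on no input and are ignored.

**Fact 2.1.** *For every density $w$ and every event $E$ concerning Bob's estimate,*
$$\Pr_w[E]=\sum_t\pi(t)\sum_{x,y}\mu_t(x)\,\nu_t(y)\,\phi_t(y)\,w(x,y),$$
*where $\phi_t(y)\in[0,1]$ does not depend on $w$.*

This is the rectangle property. A transcript occurs exactly when each party's coins are consistent with it, so $\Pr[\Pi(x,y)=t]=a_t(x)b_t(y)$. Given $y$ and $t$, Bob's coins are independent of $x$.

**Differential privacy** Closeness is preserved by post-processing and by mixtures with common weights. Throughout, let
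$$p=\frac1{1+2e^\varepsilon},\qquad \ell=\ln\frac1p>1 .$$

**Lemma 2.2.** *Let $P_0,P_1$ be $(\varepsilon,\delta)$-close.*

1. *$P_0\{z:P_0(z)>2e^\varepsilon P_1(z)\}\le2\delta$.*
2. *Let $b$ be a uniform bit and $Z\sim P_b$. With probability at least $1-3\delta$, both values of $b$ have conditional probability at least $p$ given $Z$.*

Call coordinate $i$ *exposed* if, under $U$, one value of $X_i$ has conditional probability less than $p$ given $(X_{<i},\Pi)$. The distributions of $(X_{<i},\Pi)$ given $X_i=0$ and given $X_i=1$ are mixtures of close pairs. Hence every $(\varepsilon,\delta)$-DP protocol satisfies
$$\Pr_U[i\text{ is exposed}]\le3\delta. \tag{1}$$

### 2.1 Discrepancy and flat distributions

A *subdistribution* is a function $\mu:\{0,1\}^n\to[0,1]$ of total mass $|\mu|\le1$. Let $\mathcal F_K$ be the class of subdistributions with $\mu(x)\le1/K$ for all $x$. A class is *downward closed* if it contains every subdistribution lying pointwise below one of its members. The class $\mathcal F_K$ is downward closed.

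**Definition 2.3 (Discrepancy).** For a density $w$ and classes $\mathcal A,\mathcal B$ of subdistributions, let
$$\operatorname{disc}(w;\mathcal A,\mathcal B)=\sup_{\mu\in\mathcal A,\ \nu\in\mathcal B}\Big|\sum_{x,y}\mu(x)\nu(y)\big(w(x,y)-1\big)\Big|.$$

The next lemma follows the random construction of two-source extractors by Chor and Goldreich (1988). Appendix D proves both lemmas of this section.

**Lemma 2.4.** *Let $k$ be an integer with $10^5n\le k\le2^n$. There is a nonempty $S\subseteq\{0,1\}^n\times\{0,1\}^n$ with $|S|/4^n\le10^5n/k$ whose density $w_S=4^n\mathbf 1_S/|S|$ satisfies $\operatorname{disc}(w_S;\mathcal F_k,\mathcal F_k)\le0.03$.*

## 3 The Upper Bound

**Proposition 3.1.** *Every $f$ of sensitivity one has an $(\varepsilon,0)$-DP protocol with error $3ne^{-\varepsilon}$.*

*Proof.* Alice flips each bit independently with probability $1/(1+e^\varepsilon)$ and sends the result $\tilde x$ (Warner, 1965). Bob outputs $f(\tilde x,y)$. Changing one bit of $x$ changes the probability of each message by a factor at most $e^\varepsilon$. The error is at most the number of flips, whose mean is below $ne^{-\varepsilon}$. Markov's inequality finishes the proof. ∎

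In the range of Theorem 1.3, the same order of error is possible with a public estimate. For $\varepsilon\ge1$, Bob announces $\lfloor f(\tilde x,y)\rfloor$ plus discrete Laplace noise. For $\varepsilon<1$, a constant answer suffices.

## 4 The Lower Bound

### 4.1 The reduction

**Definition 4.1 (List Reconstruction Attack).** Given a transcript $t$ and a parameter $K$, the attack on Alice outputs $\{x:\mu_t(x)>1/K\}$, a list of fewer than $K$ inputs. It *succeeds* if the list contains $X$. The attack on Bob is defined in the same way. Success probabilities are taken under $U$.

For the extensions we need a more general notion. A protocol *hides Alice's input in a class $\mathcal A$ with loss $\beta$* if there are $\mu'_t\in\mathcal A$ with $\mu'_t\le\mu_t$ and
$$\sum_t\pi(t)(1-|\mu'_t|)\le\beta.$$
The same definition applies to Bob. If the attack succeeds with probability $\beta$, then deleting its list from $\mu_t$ hides the input in $\mathcal F_K$ with loss $\beta$.

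**From estimation to reconstruction** The following lemma carries information about uniform inputs over to correlated inputs.

**Lemma 4.2.** *Suppose a protocol hides Alice's input in $\mathcal A$ with loss $\beta_A$, and Bob's input in a downward closed class $\mathcal B$ with loss $\beta_B$. For every density $w$ and every event $E$ concerning the estimate,*
$$\Pr_w[E]\ \ge\ \Pr_U[E]-\beta_A-\beta_B-\operatorname{disc}(w;\mathcal A,\mathcal B).$$

*Proof.* All terms in Fact 2.1 are nonnegative, so replacing $\mu_t,\nu_t$ by $\mu'_t,\nu'_t$ can only decrease the sum. Since $\nu'_t\phi_t\in\mathcal B$,
$$\Pr_w[E]\ \ge\ \sum_t\pi(t)\sum_{x,y}\mu'_t(x)\nu'_t(y)\phi_t(y)-\operatorname{disc}(w;\mathcal A,\mathcal B).$$
The function $\mu_t(x)\nu_t(y)-\mu'_t(x)\nu'_t(y)$ is nonnegative, and its total mass is
$$1-|\mu'_t||\nu'_t|\le(1-|\mu'_t|)+(1-|\nu'_t|).$$
The double sum is therefore at least $\Pr_U[E]-\beta_A-\beta_B$. ∎

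**Hard instance** Assume $n\ge1200e^\varepsilon$. Since $p\ge e^{-\varepsilon}/3$, the quantity $u=pn$ is at least $400$. Set
$$K=e^{u\ell/8},\qquad k=\lfloor K\rfloor,\qquad R=u/200 .$$
A Hamming ball of radius $R$ in $\{0,1\}^{2n}$ has size
$$V\le(2en/R)^R=(400e/p)^{u/200}\le e^{u\ell/25},$$
because $\ln(400e)<7<7\ell$. Using $k\ge K/2$ and $n=ue^\ell$, we obtain
$$\frac{10^5n}{k}\,V\ \le\ 2\cdot10^5\,u\,e^{-(0.085u-1)\ell}\ \le\ 0.01. \tag{2}$$
In particular, $k\ge10^5n$. Also $k\le2^n$, since $p\ell\le1/e$.

Take $S$ from Lemma 2.4 and define
$$f(x,y)=\operatorname{dist}\big((x,y),S\big),$$
where $\operatorname{dist}$ is Hamming distance. This function has sensitivity one and vanishes on $S$. By (2) and a union bound over $S$,
$$\Pr_U[f(X,Y)>R]\ge0.99. \tag{3}$$

### 4.2 The analysis

Privacy limits the attack as follows. The proof is in Appendix E.

**Lemma 4.3.** *For an $(\varepsilon,\delta)$-DP protocol and $K=e^{pn\ell/8}$, each list reconstruction attack succeeds with probability at most $6\delta+e^{-pn/8}$.*

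*Proof of Theorem 1.3.* Suppose an $(\varepsilon,1/50)$-DP protocol estimates $f$ with error $R/2$. Let $E$ be the event that the estimate exceeds $R/2$. By (3), $\Pr_U[E]\ge0.99\cdot\frac23=0.66$. Since $f$ vanishes on $S$, we have $\Pr_{w_S}[E]\le1/3$.

Let $\beta_A,\beta_B$ be the success probabilities of the two attacks. As $\mathcal F_K\subseteq\mathcal F_k$, Lemmas 2.4 and 4.2 give
$$\beta_A+\beta_B\ge0.66-\tfrac13-0.03>0.29 .$$
Lemma 4.3 gives $\beta_A+\beta_B\le2(0.12+e^{-50})<0.25$, a contradiction.

Finally, $R/2=pn/400\ge ne^{-\varepsilon}/1200$. Proposition 3.1 supplies the matching upper bound. ∎

## 5 Conclusion

The worst-case error of two-party differential privacy for statistics of sensitivity one is $\Theta(ne^{-\varepsilon})$, under both pure and approximate privacy.

Some questions remain. The function attaining the optimal dependence on $\varepsilon$ is not explicit, and our efficient function has a worse dependence. For connected components, we leave a logarithmic gap from the trivial upper bound and require $\delta=O(1/N)$. We also do not characterize the optimal error of each individual function.

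## A Overview of the Appendix

Appendix B covers related work, and Appendix C states the external tools. Appendices D and E contain the proofs omitted from Sections 2 and 4. Appendix F proves Theorems 1.4 and 1.5.

## B Other Related Work

**Distributed DP** Goyal et al. (2013) study two-party privacy for Boolean functions. Kairouz et al. (2015) show that randomized response is optimal when each party holds one bit. Haitner et al. (2022) use reconstruction to show that sufficiently accurate computationally private protocols for inner product imply key agreement. Chen and Peng (2026) show that interaction improves locally private subgraph counting by a polynomial factor. Theorem 1.3 shows that no such gain holds for all two-party statistics of sensitivity one.

**DP lower bounds** Reconstruction attacks originate with Dinur and Nissim (2003). The observation that a private transcript leaves two independent sources of unpredictable bits is due to McGregor et al. (2010). Inequality (1) is a form of it.

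**Communication and pseudorandomness** Lemma 4.2 is an argument of the corruption type (Yao, 1983; Babai et al., 1986), with hiding in place of a bound on communication. Braverman and Weinstein (2012) relate discrepancy to information cost. Appendix F.1 uses small-bias sets (Naor and Naor, 1993), built by the standard concatenation of an algebraic-geometric code with a Hadamard code. Lemma F.3 is a version of the extractor theorem of Vazirani (1987), proved by a moment argument like that of McGregor et al. (2010). Verbin and Yu (2011) also encode a parity as one cycle versus two.

## C Supplementary Tools

**Fact C.1 (Bernstein's Inequality).** *If $Z$ is a sum of independent Bernoulli variables and $s>0$, then*
$$\Pr[|Z-\mathbb EZ|\ge s]\le2\exp\Big(-\frac{s^2}{2(\mathbb EZ+s/3)}\Big).$$

**Fact C.2 (Group Privacy).** *Under $(\varepsilon,\delta)$-DP, inputs at distance $j$ have $(j\varepsilon,\,je^{(j-1)\varepsilon}\delta)$-close transcript distributions.*

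**Fact C.3 (Algebraic-Geometric Codes;** Garcia and Stichtenoth, 1996; Shum et al., 2001; Skorobogatov and Vlăduţ, 1990**).** *Fix a power of four $q\ge16$. There is an infinite increasing sequence of lengths $M$, with bounded ratio between consecutive terms, and there are integers $0\le g\le M/(\sqrt q-1)$, such that the following holds. For every integer $h\ge0$ with $2g-2<h<M$, one can construct in polynomial time a generator matrix of a linear code $D\subseteq\mathbb F_q^M$ of dimension $h-g+1$ and distance at least $M-h$. The dual code $D^\perp$ has distance at least $h-2g+2$. It can be decoded in polynomial time from $\lfloor(h-3g+1)/2\rfloor$ errors.*

## D Deferred Proofs from Section 2

### D.1 Proof of Lemma 2.2

Let $E_0=\{z:P_0(z)>2e^\varepsilon P_1(z)\}$. Then
$$P_0(E_0)\le e^\varepsilon P_1(E_0)+\delta\le\tfrac12P_0(E_0)+\delta,$$
which proves the first claim. It follows that $P_1(E_0)\le\delta$, so $\Pr[Z\in E_0]\le3\delta/2$. The symmetric set $E_1$ satisfies the same bound. Outside $E_0\cup E_1$, the two likelihoods are within a factor $2e^\varepsilon$ of each other. Both conditional probabilities are then at least $p$. ∎

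### D.2 Proof of Lemma 2.4

Let $\eta=0.01$ and $\rho=9n/(\eta^2k)\le1$. Include each pair in $S$ independently with probability $\rho$. For nonempty $A,B\subseteq\{0,1\}^n$ of size at most $k$, Fact C.1 shows that
$$\big|\,|S\cap(A\times B)|-\rho|A||B|\,\big|\le\eta\rho k^2 \tag{4}$$
fails with probability at most $2e^{-\eta^2\rho k^2/3}=2e^{-3nk}$. There are at most $2^{2nk}$ such pairs of sets, so some $S$ satisfies (4) for all of them.

Averaging (4) over all sets of size exactly $k$ gives $|S|/4^n=\kappa\rho$ with $|\kappa-1|\le\eta$. Thus $S$ is nonempty and has the claimed size.

The extreme points of $\mathcal F_k$ are the functions $\mathbf 1_A/k$ with $|A|\le k$. By bilinearity, (4) implies that all $\mu,\nu\in\mathcal F_k$ satisfy
$$\Big|\rho^{-1}\sum_{(x,y)\in S}\mu(x)\nu(y)-|\mu||\nu|\Big|\le\eta .$$
Since $w_S=\mathbf 1_S/(\kappa\rho)$, the discrepancy is at most $(\eta+|1-\kappa|)/\kappa\le0.03$. ∎

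## E Deferred Proofs from Section 4

### E.1 Proof of Lemma 4.3

We consider Alice and work under $U$. Let $Q_i$ be the conditional probability, given $(X_{<i},\Pi)$, of the value that $X_i$ actually takes. Then $\mu_\Pi(X)=\prod_iQ_i$.

Whether $i$ is exposed is determined by $(X_{<i},\Pi)$. If it is not exposed, the two conditional probabilities are $v$ and $1-v$ for some $v\in[p,1-p]$. By convexity and $p^{1/\ell}=1/e$,
$$\mathbb E\big[Q_i^{1/\ell}\mid X_{<i},\Pi\big]=v^{1+1/\ell}+(1-v)^{1+1/\ell}\le\frac pe+1-p\le e^{-p/2}.$$
If $i$ is exposed, this expectation is at most $1$.

Let $G$ be the number of coordinates that are not exposed. Conditioning successively on the coordinates gives
$$\mathbb E\big[\mu_\Pi(X)^{1/\ell}\,e^{pG/2}\big]\le1 .$$
If $\mu_\Pi(X)>1/K$ and $G\ge n/2$, the quantity inside this expectation exceeds $e^{-pn/8}e^{pn/4}=e^{pn/8}$. By Markov's inequality, this happens with probability at most $e^{-pn/8}$.

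By (1), $\mathbb E[n-G]\le3\delta n$, so $\Pr[G<n/2]\le6\delta$. Adding the two probabilities proves the lemma. ∎

## F Extensions

### F.1 An efficient hard function

A matrix $H\in\mathbb F_2^{m\times n}$ is *$\lambda$-biased* if
$$\Big|\frac1n\sum_{i=1}^n(-1)^{\langle z,He_i\rangle}\Big|\le\lambda\qquad\text{for every nonzero }z\in\mathbb F_2^m.$$
In this subsection, fix
$$\lambda=e^{-\varepsilon/2}/40,\qquad \Lambda=32e^\varepsilon,\qquad\text{so that }\Lambda\lambda^2=0.02 .$$
Let $H$ be $\lambda$-biased and let $C=\ker H$. Since $\lambda<1$, the matrix has rank $m$, and the syndrome $HX$ is uniform under $U$.

Let $P$ be the transition matrix of the walk $s\mapsto s+He_I$ on $\mathbb F_2^m$, with $I$ uniform in $[n]$. Let $J$ be the matrix with all entries $2^{-m}$. The characters diagonalize $P$, so in operator norm
$$\|P-J\|\le\lambda,\qquad\|P^2-J\|\le\lambda^2. \tag{5}$$
Let $\mathcal S$ be the class of subdistributions that give mass at most $\Lambda2^{-m}$ to every coset of $C$. This class is downward closed.

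**Lemma F.1.** *An $(\varepsilon,\delta)$-DP protocol hides each party's input in $\mathcal S$ with loss $4\delta+0.02$.*

*Proof.* Let $\sigma_t$ be the distribution of $HX$ given $t$, and put $\theta=e^{-\varepsilon}/2=16/\Lambda$. It suffices to bound $\Pr_U[\sigma_\Pi(HX)>\Lambda2^{-m}]$, since we can delete the corresponding cosets from $\mu_t$.

Flipping bit $i$ maps the coset with syndrome $s$ bijectively to the coset with syndrome $s+He_i$. The transcript distributions given these two syndromes are therefore $(\varepsilon,\delta)$-close. Since $\sigma_t(s)$ is proportional to $\Pr_U[t\mid HX=s]$, Lemma 2.2 gives, for each $i$,
$$\Pr_U\big[\sigma_\Pi(HX+He_i)<\theta\,\sigma_\Pi(HX)\big]\le2\delta.$$
Call $s$ *isolated for $t$* if $\sigma_t(s+He_i)<\theta\sigma_t(s)$ for more than half of the indices $i$. By Markov's inequality, $HX$ is isolated for $\Pi$ with probability at most $4\delta$.

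Now fix $t$. Let $T$ consist of the syndromes $s$ that are not isolated and have $\sigma_t(s)>\Lambda2^{-m}$. Put $\gamma=\sigma_t(T)$, $b=\sqrt{\sigma_t}$ and $a=b\mathbf 1_T$. As no element of $T$ is isolated,
$$\langle a,Pb\rangle\ge\frac{\sqrt\theta}2\,\gamma=\frac{2\gamma}{\sqrt\Lambda}.$$
On the other hand, $\|a\|_1\le\gamma2^{m/2}/\sqrt\Lambda$ and $\|b\|_1\le2^{m/2}$, while $\|a\|_2=\sqrt\gamma$ and $\|b\|_2=1$. By (5),
$$\langle a,Pb\rangle\le\frac\gamma{\sqrt\Lambda}+\lambda\sqrt\gamma .$$
Hence $\gamma\le\Lambda\lambda^2=0.02$. Averaging over $t$ and adding the probability of isolation completes the proof. ∎

**Proposition F.2.** *Let $R>2$, and suppose a uniform word has distance at least $R$ from $C$ with probability at least $0.9$. Then no $(\varepsilon,1/50)$-DP protocol estimates*
$$f(x,y)=\min\{\operatorname{dist}(x\oplus y,C),\,R\}$$
*with error less than $(R-2)/2$.*

*Proof.* Draw $X$ uniformly and set $Y=X\oplus Z\oplus e_I\oplus e_{I'}$, where $Z\in C$ and $I,I'\in[n]$ are uniform and independent. Then $f(X,Y)\le2$, and the pair has density $w(x,y)=2^mP^2(Hx,Hy)$.

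For $\mu,\nu\in\mathcal S$, let $\bar\mu,\bar\nu$ be their images under $H$. Each has squared Euclidean norm at most $\Lambda2^{-m}$. By (5),
$$\Big|\sum_{x,y}\mu(x)\nu(y)(w(x,y)-1)\Big|=2^m\big|\langle\bar\mu,(P^2-J)\bar\nu\rangle\big|\le\Lambda\lambda^2=0.02.$$

Let $E$ be the event that the estimate exceeds $(R+2)/2$. A protocol with error less than $(R-2)/2$ has $\Pr_U[E]\ge0.6$ and $\Pr_w[E]\le1/3$. But Lemmas 4.2 and F.1 give
$$\Pr_w[E]\ge0.6-2(0.08+0.02)-0.02=0.38,$$
a contradiction. ∎

*Proof of Theorem 1.4.* Choose a constant power of four $q$ with $\sqrt q\ge1+6/\lambda$ and $q^{\lambda/2}\ge4$. Apply Fact C.3 with a large length $M$ and $h=\lfloor\lambda M\rfloor$. Then $g\le\lambda M/6$. The code $D$ has dimension $d\ge5\lambda M/6$, and $D^\perp$ is uniquely decodable in polynomial time from $R=\lfloor\lambda M/4\rfloor$ errors. Let $\Gamma\in\mathbb F_q^{d\times M}$ generate $D$.

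Index $n=qM$ bits by the pairs $(j,\xi)\in[M]\times\mathbb F_q$. Define the $\mathbb F_2$-linear maps
$$\psi(x)_j=\sum_{\xi\in\mathbb F_q}x_{j,\xi}\,\xi,\qquad Hx=\Gamma\psi(x).$$

*Bias.* Every nonzero $\mathbb F_2$-linear functional on $\mathbb F_q^d$ has the form $s\mapsto\operatorname{Tr}(z^\top s)$ with $z\ne0$. On column $(j,\xi)$ of $H$ it takes the value $\operatorname{Tr}(\xi\,(z^\top\Gamma)_j)$. The corresponding sign averages to zero over $\xi$ unless $(z^\top\Gamma)_j=0$. A nonzero word of $D$ has at most $\lambda M$ zero coordinates, so $H$ is $\lambda$-biased.

*Distance.* A bit flip changes at most one symbol of $\psi(x)$, and any change to one symbol can be made by one flip. Therefore $\operatorname{dist}(x,C)=\operatorname{dist}(\psi(x),D^\perp)$. For uniform $x$, the word $\psi(x)$ is uniform. It lies within distance $R$ of $D^\perp$ with probability at most
$$2^Mq^{R-d}\le2^Mq^{-\lambda M/2}\le2^{-M}.$$
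So Proposition F.2 applies with $R=\Omega_\varepsilon(n)$. Its function $f$ has sensitivity one.

*Efficiency.* Run the decoder on $\psi(x\oplus y)$. If it returns a word of $D^\perp$ within distance $R$, output that distance. Otherwise output $R$.

For other input lengths, use the largest admissible $qM\le n$ and ignore the remaining bits. This loses only a constant factor. ∎

### F.2 Counting connected components

As in the graph construction of Chen, Bai and Peng (2026), we encode private bits as edges of a fixed public layout. We first need a discrepancy bound for the inner product modulo two.

Let $\mathcal A_L$ be the class of subdistributions on $\{0,1\}^L$ of the form $\mu(x)=\prod_i\tau_i(x_i\mid x_{<i})$, where each pair $\tau_i(0\mid x_{<i}),\tau_i(1\mid x_{<i})$ lies in $[0,1-p]$ and has sum at most $1$. Let $\mathcal B_L$ be the class $\mathcal F_K$ on $\{0,1\}^L$ with $K=(1-p)^{-L}$. Then $\mathcal A_L\subseteq\mathcal B_L$.

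An $(\varepsilon,\delta)$-DP protocol on $L$-bit inputs hides each input in $\mathcal A_L$ with loss $3L\delta$. To see this, factor $\mu_t$ into conditional probabilities, set both factors to zero at every exposed coordinate, and apply (1).

**Lemma F.3.** *Let $r\ge2$ satisfy $(1-p)^{r-1}\le p$. For all $\mu\in\mathcal A_L$ and $\nu\in\mathcal B_L$,*
$$\Big|\sum_{x,y}\mu(x)\nu(y)(-1)^{\langle x,y\rangle}\Big|\le(1-p^2)^{L/r}.$$

*Proof.* Write $\hat\mu(y)=\sum_x\mu(x)(-1)^{\langle x,y\rangle}$. We show by induction that $\sum_y|\hat\mu(y)|^r\le(1+p)^L$. The case $L=0$ is immediate.

Write $\mu(b,x')=\tau_b\,\mu_b(x')$ with $\mu_b\in\mathcal A_{L-1}$. Fix $y'$ and put $v_b=|\hat\mu_b(y')|$. The numbers $|\hat\mu(0,y')|$ and $|\hat\mu(1,y')|$ are $\tau_0v_0+\tau_1v_1$ and $|\tau_0v_0-\tau_1v_1|$, in some order. By convexity, the $r$-th power of the first is at most $\tau_0v_0^r+\tau_1v_1^r$. The $r$-th power of the second is at most
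$$(\tau_0v_0)^r+(\tau_1v_1)^r\le p\,(\tau_0v_0^r+\tau_1v_1^r).$$
Summing over $y'$ completes the induction.

Hölder's inequality and $|\nu|\le1$ now give
$$\sum_y\nu(y)|\hat\mu(y)|\le\Big(\sum_y\nu(y)|\hat\mu(y)|^r\Big)^{1/r}\le\big((1-p)^L(1+p)^L\big)^{1/r}.\qquad∎$$

*Proof of Theorem 1.5.* **Graph construction.** For $x,y\in\{0,1\}^L$, a *block* has $6L$ vertices $u_{i,b}$ and $v_{i,b,a}$, where $i\in\mathbb Z_L$ and $a,b\in\{0,1\}$. For all $i,a,b$:

- Alice holds the edge $\{u_{i-1,b},\,v_{i,b,x_i}\}$.
- Bob holds the edge $\{v_{i,b,a},\,u_{i,\,b\oplus ay_i}\}$.

The vertices $v_{i,b,a}$ with $a\ne x_i$ are leaves. After deleting them, each $u_{i-1,b}$ is joined by a path of length two to $u_{i,\,b\oplus x_iy_i}$. The block therefore has two components if $\langle x,y\rangle$ is even, and one if it is odd.

Take $B=\lfloor N/(6L)\rfloor$ disjoint blocks and leave the other vertices isolated. The number of components is a public constant minus the number $Z$ of odd blocks.

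**Privacy of one block.** Flipping one bit adds two edges and removes two. By Fact C.2, an $(\varepsilon,\delta)$-DP graph protocol gives an $(\varepsilon',\delta')$-DP protocol on the bits, with $\varepsilon'=4\varepsilon$ and $\delta'=4e^{3\varepsilon}\delta$. Define $p$ and $r$ using $\varepsilon'$.

A uniform block conditioned to be even has density
$$w(x,y)=\frac{1+(-1)^{\langle x,y\rangle}}{1+2^{-L}}.$$
By Lemma F.3, we can choose $L=\Theta_\varepsilon(\log N)$ with $L\ge2$ so that
$$\operatorname{disc}(w;\mathcal A_L,\mathcal B_L)\le(1-p^2)^{L/r}+2^{-L}\le\frac1{20N}.$$

**Combining the blocks.** Start with independent uniform blocks and condition them to be even, one at a time. At each step, fix the inputs of all other blocks. What remains is an $(\varepsilon',\delta')$-DP protocol on one block. By Lemma 4.2, the step decreases the probability of any event concerning the estimate by at most $6L\delta'+1/(20N)$. If $\delta\le c/N$ for small enough $c$, the total decrease is at most $N\delta'+1/20\le0.1$.

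Suppose the error is less than $B/8$, and let $E$ be the event that the resulting estimate of $Z$ exceeds $B/8$. A uniform block is odd with probability at least $3/8$. For large $N$, uniform inputs thus have $Z\ge B/4$ with probability at least $0.9$, and $E$ has probability at least $0.6$. When all blocks are even, $Z=0$ and $E$ has probability at most $1/3$. This decrease exceeds $0.1$, a contradiction. The error is therefore at least $B/8=\Omega_\varepsilon(N/\log N)$. ∎
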